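\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\title{Smooth foliations by circles on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nowhere vanishing vector field on a closed manifold of dimension at least eight is homotopic to a $C^\infty$ vector field all of whose orbits are closed. Hence a closed connected manifold in these dimensions has a smooth foliation by circles if and only if its Euler characteristic is zero. As applications, we obtain smooth foliations by circles of hyperbolic manifolds and of manifolds with non-zero signature, and a smooth foliation with all leaves compact and a non-zero secondary characteristic class.
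\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Epstein showed in \cite{Ep} that a flow on a closed three-manifold whose orbits are all circles is a reparametrized circle action. The periodic orbit conjecture predicted the same in every dimension. It was disproved in dimension five by Sullivan and Thurston \cite{Su}, and in dimension four by Epstein and Vogt \cite{EV}, through examples with orbits of unbounded length (see also \cite{EMS,Wa}). These examples leave a basic existence problem: which closed manifolds carry a smooth flow with all orbits circles, and in which homotopy classes of vector fields? Circle actions are little guide here. A closed oriented manifold with a fixed-point-free circle action has vanishing Pontryagin numbers and vanishing simplicial volume \cite{Gr1,Ya}, while a flow without zeros exists as soon as the Euler characteristic vanishes.

In this work we solve the existence problem in dimension at least eight. Theorem \ref{thm:main} states that \emph{every nowhere vanishing vector field on a closed manifold of dimension $n\geqslant 8$ is homotopic, through nowhere vanishing fields, to a $C^\infty$ field with all orbits closed}. There is no hypothesis on the fundamental group or on orientability. Our argument does not reach dimensions four to seven, and it does not give real analytic fields.

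The closest earlier results are of two kinds. On open manifolds, Reeb \cite{Re} found a foliation by circles with locally unbounded lengths, and Vogt \cite{Vo} foliated $\RR^3$ and other punctured three-manifolds by circles. On closed manifolds, Asimov \cite{As1,As2} proved that in dimension at least four every homotopy class of nowhere vanishing fields contains a Morse--Smale field. Such a field has only finitely many closed orbits. We have found in the literature no general existence theorem for foliations by circles on closed manifolds.

A second motivation comes from characteristic classes. The residual secondary classes of a foliation with all leaves compact are known to vanish (see \cite{HH} and the survey \cite{Hu}), and it is natural to ask whether all of its secondary classes do. Corollary \ref{cor:secondary} shows that they need not, even for a smooth foliation of a closed manifold.

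The proof builds the manifold by adding one stratum at a time. Each stratum carries a circle action. We conjugate the flow already constructed on its complement, so that it converges smoothly to that action. Several of the tools are borrowed. The strata come from Asimov's round handles \cite{As1}. Lemma \ref{lem:twist} is a form of Nash's twist \cite{Na,Gr2}, and the use of plugs goes back to Wilson \cite{Wi}. Along a non-compact stratum the nearby orbits unwind far away, as in the examples of Reeb and Vogt. Along the last stratum, which is compact, we use the Heisenberg group as in Thurston's example \cite{Su}. Approximation by conjugation is familiar from Anosov and Katok \cite{AK}. The two new steps are a normal form for an arbitrary flow near a stratum, Proposition \ref{prop:normal}, and the realization of an arbitrary monodromy by a small perturbation of a fast rotation, Proposition \ref{prop:rotate}.

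Section \ref{sec:def} fixes our terminology on periodic fields, tubes and plugs. The normal form is obtained in Section \ref{sec:normal}. In Section \ref{sec:extension} we extend periodic fields across the core of a tube, in Proposition \ref{prop:open} for non-compact cores and in Proposition \ref{prop:closed} for the Heisenberg manifold. Section \ref{sec:existence} contains Theorem \ref{thm:main} and its consequences. The round handle decomposition that we need is derived in Appendix \ref{sec:round}.

\section{Definitions and basic properties}\label{sec:def}

This section sets up the local model in which the whole construction takes place. Unless stated otherwise, all objects are of class $C^\infty$ and manifolds have no boundary. A \emph{homotopy} of nowhere vanishing vector fields is always through such fields. Continuous homotopies suffice, as they can be smoothed.

\subsection{Periodic vector fields}

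\begin{definition}
A vector field is \emph{periodic} if it vanishes nowhere and all its orbits are closed. A manifold $V$ is \emph{flexible} if every nowhere vanishing vector field on $V$ is homotopic to a periodic one.
\end{definition}

No bound on the periods is required. Two fields $X$ and $X'$ are \emph{equivalent} if $X'=f\,\phi_*X$ for a diffeomorphism $\phi$ and a positive function $f$. Equivalence preserves periodicity.

Some of our diffeomorphisms are infinite compositions. Suppose that $\psi_1,\psi_2,\ldots$ have compact supports which form a locally finite family, and that $\psi_m$ moves points by less than $2^{-m}$ in a complete metric. Then $\psi_1\cdots\psi_m$, $\psi_m\cdots\psi_1$ and their inverses are eventually independent of $m$ on each compact set. Hence both sequences converge to diffeomorphisms.

The next lemma provides the functions by which we rescale.

\begin{lemma}\label{lem:flat}
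Let $R\subset\RR^m$ be open, and let $\mathcal{L}_1,\ldots,\mathcal{L}_s$ be linear differential operators with smooth coefficients on $R$. Let $\{P_i\}$ be a locally finite family of disjoint compact subsets of $R$, and let $\delta_i>0$. There is a smooth function $\eps>0$ on $R$, constant and less than $\delta_i$ on each $P_i$, such that every $\mathcal{L}_j\eps$ extends by zero to a smooth function on $\RR^m$.
\end{lemma}

\begin{proof}
Choose compactly supported functions $\chi_l\geqslant 0$ on $R$, with locally finite supports and positive sum. We can arrange that each $P_i$ meets the support of exactly one of them, and that this one equals $1$ on $P_i$. Put $\eps=\sum_l\eta_l\chi_l$. Take the constants $\eta_l>0$ so small that the bounds on the $P_i$ hold and $\|\eta_l\mathcal{L}_j\chi_l\|_{C^l}\leqslant 2^{-l}$ for all $j$. Then $\sum_l\eta_l\mathcal{L}_j\chi_l$ converges in $C^\infty(\RR^m)$.
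\end{proof}

\subsection{Tubes}\label{subsec:tubes}

\begin{definition}
Let $F$ be a closed manifold with a free action of $S^1=\RR/\ZZ$, generated by a vector field $\theta$. A \emph{tube} with fibre $F$ in a manifold $V$ is an open embedding
$$
F\times\RR^a\times\RR^b\subset V,\qquad b\geqslant 1,\quad a+b\geqslant 5,
$$
such that $F\times\RR^a\times\{|v|\leqslant\rho\}$ is closed in $V$ for all $\rho$. Its \emph{core} is $B=F\times\RR^a\times\{0\}$.
\end{definition}

We write $(u,v)$ for points of $\RR^a\times\RR^b$, and put
$$
V^\circ=V\setminus B,\qquad R=\{(u,v): v\neq 0\},\qquad R_\rho=\{(u,v): 0<|v|\leqslant\rho\}.
$$
A statement holds \emph{over} $A\subset R$ if it holds on $F\times A$. A diffeomorphism of $F\times R$ supported over some $R_\rho$ extends by the identity to $V^\circ$.

Let $z$ be the first coordinate of $\RR^{a+b}$, and $y=(y_1,y_2,\ldots)$ the remaining ones. On the tube we consider
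\begin{equation}\label{eq:alpha}
Y=\partial_z,\qquad \alpha=dz+y_1\,dy_2+y_3\,dy_4.
\end{equation}
Thus $\alpha(Y)=1$ and $\alpha\wedge(d\alpha)^2$ vanishes nowhere.

The tube deformation retracts to $F$, and $\dim F\leqslant\dim V-5$. Hence any two nowhere vanishing fields on it are homotopic. It follows that each homotopy class on $V$ contains a field $Z$ with
\begin{equation}\label{eq:Z}
Z=Y\quad\text{where }|v|\leqslant 5.
\end{equation}
We fix such a field. A nowhere vanishing field on $V^\circ$ is \emph{horizontal} if its projection to $TR$ has no zeros over $R_3$. It is \emph{admissible} if it is homotopic to $Z|_{V^\circ}$ through horizontal fields.

\begin{lemma}\label{lem:homotopy}
Let $X$ be a vector field on $V$ which equals $\theta$ on $B$ and is admissible on $V^\circ$. Then $X$ is homotopic to $Z$.
\end{lemma}

\begin{proof}
Let $X_\lambda$ be a horizontal homotopy from $Z$ to $X$ on $V^\circ$. Choose a positive function $f$ on $V^\circ$ such that $fX_\lambda$ tends to zero at $B$, uniformly in $\lambda$. Let $\kappa\geqslant0$ equal $1$ on $B$ and be supported where $|v|\leqslant3$. The fields $\kappa\theta+fX_\lambda$ extend by $\theta$ across $B$, and they have no zeros by horizontality. For the same reason, the linear homotopies from $\kappa\theta+fZ$ to $Z$ and from $\kappa\theta+fX$ to $X$ have no zeros on $V^\circ$. On $B$ they consist of convex combinations of $\theta$ and $Y$.
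\end{proof}

\subsection{Plugs}\label{subsec:plugs}

Let $\Sigma$ be a manifold and $I$ a compact interval with coordinate $t$. A \emph{plug} on $\Sigma\times I$ is a field $\partial_t+G$, where $G=G_t$ is tangent to $\Sigma$ and has compact support in $\Sigma\times\Int I$. The field $G_t$ generates an isotopy $h_t$ starting at the identity. Its endpoint is the \emph{monodromy} of the plug. It lies in the group $\Diff_c(\Sigma)_0$ of diffeomorphisms which are isotopic to the identity with compact support.

Two plugs with the same monodromy are related by the diffeomorphism
$$
(q,t)\longmapsto(h'_th_t^{-1}(q),t),
$$
which has compact support in $\Sigma\times\Int I$. They are also linearly homotopic through plugs. A factorization of the monodromy can be realized by placing the factors in successive subintervals of $I$. We shall combine this with the fragmentation lemma \cite{Ba}: for any open cover of $\Sigma$, the groups $\Diff_c(O)_0$, with $O$ in the cover, generate $\Diff_c(\Sigma)_0$.

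In a tube, a \emph{time function} is an affine function $t$ on $\RR^{a+b}$ with $Yt=1$. In the coordinates $(y,t)$ we have $Y=\partial_t$. A \emph{box} is a subset $P=\overline D\times I$ of $R$ in such coordinates, where $D$ is an open ball. A plug over $P$ is a plug with $\Sigma=F\times D$. By the previous paragraph, replacing plugs over a locally finite family of disjoint boxes in $R_2$ by plugs with the same monodromies preserves both the equivalence class and admissibility.

\section{Normal form near the core}\label{sec:normal}

The goal of this section is to show that any field on $V^\circ$ homotopic to $Z$ is equivalent, near the core, to the constant field $Y$ with disjoint plugs inserted. Different plugs have different time functions, and this is what allows the result to have closed orbits. Periodicity is not used here.

\subsection{Isotopies of one-forms}

We say that a one-form $\beta$ is \emph{twisted} if $\beta\wedge(d\beta)^2$ vanishes nowhere. This condition is invariant under diffeomorphisms. The parameter $\lambda$ ranges over $[0,1]$.

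\begin{lemma}\label{lem:twist}
Let $\beta_\lambda$ be a smooth family of twisted forms on a manifold $U$, and let $x$ be a function on $U$. Let $c$ be a function with compact support in $(0,1]\times U$, such that $\beta_\lambda\wedge dx\neq0$ on $\supp c$. Then there is an isotopy $\psi_\lambda$, with $\psi_0=\Id$, such that $\psi_\lambda^*\beta_\lambda$ is arbitrarily $C^0$-close to $\beta_\lambda+c\,dx$, uniformly in $\lambda$. The isotopy can be taken arbitrarily $C^0$-small, with compact support in any given neighbourhood of $\supp c$.
\end{lemma}

\begin{proof}
All choices below are smooth in $\lambda$, which we omit from the notation. We work in a neighbourhood of $\supp c$ on which $\lambda>0$ and $\beta\wedge dx\neq0$. Choose there a field $\mathsf n$ with $\beta(\mathsf n)=1$ and $dx(\mathsf n)=0$.

The form $d\beta$ has rank at least four on $\ker\beta$. Hence it is non-zero on the hyperplane $\ker\beta\cap\ker dx$. A partition of unity gives finitely many compactly supported sections $\mathsf a_l,\mathsf b_l$ of $\ker\beta\cap\ker dx$, $l\geqslant1$, with
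$$
\sum_l l\,d\beta(\mathsf a_l,\mathsf b_l)=2c.
$$
For $\tau\in\RR$ put $\xi_\tau=\sum_l(\cos (l\tau)\,\mathsf a_l+\sin (l\tau)\,\mathsf b_l)$, and denote $\tau$-derivatives by a dot. The mean of $\frac12d\beta(\xi_\tau,\dot\xi_\tau)$ over a period is $c$. Thus the function
$$
w_\tau=\int_0^\tau\Bigl(c-\tfrac12d\beta(\xi_s,\dot\xi_s)\Bigr)ds
$$
is periodic in $\tau$. Let $\Psi_\tau$ be the time-one map of $\Xi_\tau=\delta\xi_\tau+\delta^2w_\tau\mathsf n$, where $\delta>0$ is small.

Pull back $\beta$ by $(s,\tau)\mapsto\exp(s\Xi_\tau)(p)$, for $0\leqslant s\leqslant 1$. Since $\beta(\partial_s)=\delta^2w_\tau$ along this map, we obtain
$$
\partial_s\beta(\partial_\tau)=\partial_\tau\beta(\partial_s)+d\beta(\partial_s,\partial_\tau)
=\delta^2\bigl(\dot w_\tau+s\,d\beta(\xi_\tau,\dot\xi_\tau)\bigr)(p)+O(\delta^3).
$$
Integration in $s$ gives $\beta(\dot\Psi_\tau(p))=\delta^2c(p)+O(\delta^3)$, uniformly in $\tau$ and $p$.

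Now define $\psi(p)=\Psi_{x(p)/\delta^2}(p)$. Each $\Psi_\tau$ preserves $x$, so $\psi$ is a diffeomorphism, with inverse $p\mapsto\Psi_{x(p)/\delta^2}^{-1}(p)$. It moves points by $O(\delta)$. With $\tau=x/\delta^2$, we have
$$
\psi^*\beta=\Psi_\tau^*\beta+\delta^{-2}\beta(\dot\Psi_\tau)\,dx=\beta+c\,dx+O(\delta).\qedhere
$$
\end{proof}

Repeated twists allow a twisted form to follow any path of nowhere vanishing forms.

\begin{lemma}\label{lem:follow}
Let $U$ be a complete Riemannian manifold, and let $\beta_\lambda$ be a smooth family of nowhere vanishing one-forms on $U$, equal to a twisted form $\beta_0$ for $\lambda$ near $0$. Let $C\subset U$ be closed, $O$ a neighbourhood of $C$, and $e$ a positive continuous function. There is an isotopy $\phi_\lambda$ with $\phi_0=\Id$, supported in $O$ and moving points by less than $1$, such that $|\phi_\lambda^*\beta_0-\beta_\lambda|<e$ on $C$ for all $\lambda$.
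\end{lemma}

\begin{proof}
For $f\colon U\to[0,1]$, let $\beta[f]$ be the family of forms $(\lambda,p)\mapsto\beta_{\lambda f(p)}(p)$. Choose $f$ equal to $1$ on $C$ and supported in $O$. Write $f=\sum_jf_j$ as a locally finite sum of non-negative functions, each with compact support in a coordinate chart. We pass from $\beta[0]=\beta_0$ to $\beta[f]$ by adding $f_1$ in a large number of equal parts, then $f_2$ in the same way, and so on. Each step changes the family by a small form with compact support in the product of $(0,1]$ and a chart.

In each chart take two linear coordinate systems, such that no coordinate differential of the first is proportional to one of the second. On a compact set, every non-zero covector then makes an angle bounded from below with all the coordinate lines of at least one system. A partition of unity in $(\lambda,p)$ splits each change into finitely many terms $c\,dx$, where $dx$ makes an angle bounded from below with the current form on $\supp c$. If the parts are small enough, $dx$ remains independent of the current form while these terms are added one at a time.

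We obtain a sequence of families $\gamma^1=\beta_0,\gamma^2,\ldots$, eventually equal to $\beta[f]$ on each compact set, with
$$
\gamma^{m+1}=\gamma^m+c_m\,dx_m,\qquad \gamma^m\wedge dx_m\neq0\ \text{ on }\supp c_m.
$$
The supports are locally finite. After decreasing $e$, we can therefore assume that, for each $m$, any family within $e$ of $\gamma^m$ is independent of $dx_m$ on $\supp c_m$.

Start with $\phi^1_\lambda=\Id$. Given $\phi^m_\lambda$, apply Lemma \ref{lem:twist} to the twisted forms $(\phi^m_\lambda)^*\beta_0$ and the term $c_m\,dx_m$, and set $\phi^{m+1}_\lambda=\phi^m_\lambda\psi^m_\lambda$. We require the error to be less than $2^{-m}e$, the displacement to be less than $2^{-m}$, and the supports to be locally finite and contained in $O$. The errors add, so $(\phi^m_\lambda)^*\beta_0$ stays within $e$ of $\gamma^m$ and the induction continues. The limit is the required isotopy.
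\end{proof}

\begin{corollary}\label{cor:positive}
Let $X$ be a field on $V^\circ$ homotopic to $Z|_{V^\circ}$. Then $X$ is equivalent to an admissible field $X'$ with $\alpha(X')>0$ over $R_3$.
\end{corollary}

\begin{proof}
Let $X_\lambda$ be a homotopy from $Z$ to $X$, constant near $\lambda=0$. Put $U=F\times\{0<|v|<5\}$, with a complete metric for which $|v|$ is $1$-Lipschitz. By \eqref{eq:Z} and convexity, there are forms $\beta_\lambda$ on $U$ with $\beta_\lambda(X_\lambda)>0$, and $\beta_\lambda=\alpha$ near $\lambda=0$.

Apply Lemma \ref{lem:follow} with $C=F\times R_4$ and $O=\{|v|<9/2\}$. For small $e$, the form $\phi_\lambda^*\alpha$ is positive on $X_\lambda$ along $C$. Since $\phi_\lambda(C)$ contains $F\times R_3$, the fields $(\phi_\lambda)_*X_\lambda$ are positive on $\alpha$ over $R_3$. They are horizontal, because $\alpha$ is pulled back from $R$. Take $X'=(\phi_1)_*X$.
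\end{proof}

\subsection{Decomposition into plugs}

For a field $X$ on $V^\circ$, let $\Lambda(X)\subset R$ be the complement of the largest open set over which $X$ is a positive multiple of $Y$. The following lemma removes a piece of hyperplane from $\Lambda(X)$.

\begin{lemma}\label{lem:straight}
Let $t$ be a time function, and let $S\subset R$ be a compact subset of a level of $t$, with $Xt>0$ over $S$. Let $A\subset R$ be closed and disjoint from $\Lambda(X)$. Let $\{C_j\}$ be a locally finite family of closed subsets of $R$, and let $\ell_j$ be one-forms on $R$ with $\ell_j(X)>0$ and $\ell_j(Y)>0$ over $C_j$.

There is a diffeomorphism $\phi$ such that $\Lambda(\phi_*X)$ is disjoint from $S\cup A$ and $\ell_j(\phi_*X)>0$ over $C_j$ for all $j$. It can be taken arbitrarily $C^0$-small, and supported over an arbitrarily small compact neighbourhood of $S$.
\end{lemma}

\begin{proof}
We can assume that $t=0$ on $S$ and, after rescaling, that $X=\partial_t+G_t$ over a neighbourhood of $S$, with $G_t$ tangent to the levels. Choose a function $\chi(y)$ with values in $[0,1]$, equal to $1$ near $S$ and supported close to $S$. Let $h_t$ be the isotopy generated by $\chi G_t$ for small $|t|$, with $h_0=\Id$.

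For small $\eta>0$, choose a function $\sigma(t)$ supported in $(-\eta,\eta)$, equal to $t$ near $0$, and with $-\eta\leqslant\sigma'\leqslant1$. Set $\phi(q,t)=(h_{\sigma(t)}^{-1}(q),t)$. Then
$$
\phi_*X=\partial_t+(h_\sigma^{-1})_*\bigl(G_t-\sigma'\chi G_\sigma\bigr).
$$
This equals $\partial_t$ over a neighbourhood of $S$. For small $\eta$ the field is unchanged over a neighbourhood of $A$, since $G$ vanishes near $A$. Finally,
$$
\phi_*X=\partial_t+(1-\sigma'\chi)G_t+O(\eta),\qquad 0\leqslant1-\sigma'\chi\leqslant1+\eta.
$$
Thus $\phi_*X$ is within $O(\eta)$ of a convex combination of $X$ and $Y$. Only finitely many $C_j$ meet the support, so the inequalities persist for small $\eta$.
\end{proof}

We can now prove the normal form.

\begin{proposition}\label{prop:normal}
Every field on $V^\circ$ homotopic to $Z|_{V^\circ}$ is equivalent to an admissible field $X$ with the following property. There is a family of disjoint boxes $P_i\subset\Int R_2$, locally finite in $R$, such that
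\begin{enumerate}
\item[i)] $X=Y$ over $R_1\setminus\bigcup_iP_i$,
\item[ii)] $X$ is a plug over each $P_i$,
\item[iii)] $\max_{P_i}|v|<2\min_{P_i}|v|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary \ref{cor:positive}, we start from an admissible field $X$ with $\alpha(X)>0$ over $R_3$.

Given $r\in R_1$, let $t$ be the time function with $dt=\alpha_r$ and $t(r)=0$. As $F$ is compact, all covectors close to $\alpha_r$ are positive on $X$ over a fixed neighbourhood of $r$. Take a simplex with $r$ in its interior and no facet parallel to $Y$. Flatten it by $(y,t)\mapsto(y,\delta t)$ with $\delta$ small, and then shrink it towards $r$. Each facet now lies in a level of a time function which increases along $X$ over the simplex. Cover $R_1$ by the interiors of a locally finite family of such simplices $\Delta_i$, each meeting $R_1$ and satisfying the inequality in iii). They lie in $\Int R_2$. Let $t_i$ be a time function with $Xt_i>0$ over $\Delta_i$.

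Apply Lemma \ref{lem:straight} to all the facets in turn, taking for $A$ the union of the facets already treated. We preserve the inequality $\alpha(X)>0$ over $R_3$, and the positivity of all the time functions above. The supports are taken locally finite and over $R_2$, and the displacements summable, so the process converges. The new field, still denoted by $X$, is admissible, since the linear homotopy from the old one is positive on $\alpha$ over $R_3$.

Now $\Lambda(X)$ misses every $\partial\Delta_i$. Hence the disjoint sets
$$
\Lambda_i=\bigl(\Lambda(X)\cap\Delta_i\bigr)\setminus\bigcup_{l<i}\Delta_l
$$
are compact, and open in $\Lambda(X)$. Choose open neighbourhoods $O_i$ of the $\Lambda_i$, with disjoint closures $\overline O_i\subset\Int\Delta_i$ and with $\overline O_i\cap\Lambda(X)=\Lambda_i$. Choose also compact neighbourhoods $\Lambda_i'\subset O_i$ of $\Lambda_i$, and numbers $d_i>0$ smaller than the distance from $\Lambda_i'$ to the complement of $O_i$.

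Apply Lemma \ref{lem:straight} again, with supports over $O_i$, to the finitely many non-empty sets $\Lambda_i'\cap\{t_i=ld_i\}$, $l\in\ZZ$. We include $\overline O_i\setminus\Int\Lambda_i'$ in $A$, and preserve the same inequalities. Afterwards $\Lambda(X)\cap O_i$ is a finite union of compact subsets of $\Lambda_i'$, one in each open slab between consecutive levels. By the choice of $d_i$, each of them lies in the interior of a product $\overline\Omega\times I\subset O_i$ contained in that slab, with $\Omega$ open in the $y$-coordinates. After rescaling, $X$ is a plug on each $(F\times\Omega)\times I$, and it equals $Y$ over the rest of $R_1$.

Finally, fragment the monodromy of each plug with respect to the sets $F\times D$, where $D$ is a ball with $\overline D\subset\Omega$. Placing the factors in disjoint subintervals of $I$ gives the boxes $P_i$.
\end{proof}

\section{Extension across the core}\label{sec:extension}

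In this section we show, for two kinds of tubes, that flexibility passes from $V^\circ$ to $V$. In both cases we add a very large multiple of $\theta$ to the normal form by a conjugation, and then rescale. The plugs need care, because they are not invariant under $\theta$.

\subsection{Non-compact cores}

If the core is not compact, the plugs can be moved away from it.

\begin{proposition}\label{prop:open}
Consider a tube in $V$ with $F=S^1$ and $a\geqslant1$. If $V^\circ$ is flexible, then so is $V$.
\end{proposition}

\begin{proof}
Let $Z$ be as in \eqref{eq:Z}. By hypothesis and Proposition \ref{prop:normal}, there is a periodic admissible field $X$ on $V^\circ$ in normal form, with boxes $P_i$.

Choose points $(u_i,v_i)\in\Int P_i$ with $u_i\neq0$ and with the $v_i$ distinct. Choose $s_i>1$ with $s_i|u_i|\geqslant i$. The segments from $(u_i,v_i)$ to $(s_iu_i,v_i)$ are disjoint. They are locally finite in $R$, since $v$ is constant and $|u|$ increases along each of them. By pushing along these segments we obtain a diffeomorphism $\Psi_1$ of $R$ which takes $(u_i,v_i)$ to $(s_iu_i,v_i)$ for all $i$. Next, let $\Psi_0$ shrink each box $P_i$ towards $(u_i,v_i)$, so much that $\Psi_1\Psi_0(P_i)$ lies within distance $1$ of $(s_iu_i,v_i)$.

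Each of $\Psi_0$ and $\Psi_1$ is the end of an isotopy supported in a locally finite union of disjoint compact subsets of $R_2$. We can assume that $|v|$ varies by a factor less than $2$ on each of these subsets. Hence $\Psi=\Psi_1\Psi_0$ satisfies $\Psi(R_1)\supset R_{1/4}$. The compact sets $\Psi(P_i)$ tend to infinity, so their union misses a neighbourhood of $\RR^a\times\{0\}$. Therefore $X'=(\Id\times\Psi)_*X$ equals $Y'=\Psi_*Y$ on a punctured neighbourhood of $B$.

By Lemma \ref{lem:flat}, there is a function $\eps>0$ on $R$ such that $\eps Y'$ extends smoothly by zero. Since $a\geqslant1$, the set $R$ is a union of complete $z$-lines. Thus the equation $Y'f=1/\eps$ has a smooth solution on $R$. Let $\kappa$ equal $1$ on $R_1$ and be supported in $R_2$, and put
$$
\Phi(q,r)=\bigl(q+\kappa(r)f(r),r\bigr),\qquad (q,r)\in S^1\times R.
$$
On a punctured neighbourhood of $B$ we have
$$
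\eps\,\Phi_*X'=\theta+\eps Y'.
$$
So a positive multiple of $\Phi_*X'$ extends smoothly to $V$, with value $\theta$ on $B$. The extension is periodic. Both $\Id\times\Psi$ and $\Phi$ are isotopic to the identity through maps which send fibres to fibres and are supported over $R_2$. They therefore preserve admissibility, and Lemma \ref{lem:homotopy} completes the proof.
\end{proof}

\subsection{Plugs in a fast rotation}

Near a compact core the plugs cannot be moved away. Instead we change them, keeping their monodromy, so that they become almost invariant under $\theta$. Throughout this subsection, $\Sigma$ is a manifold of dimension at least three with a free circle action $\Theta_s$, generated by $\theta$.

A \emph{circle chart} is an invariant open subset of $\Sigma$, identified with $S^1\times Q$ in such a way that $\Theta_s$ acts only on $Q$. A \emph{slide} is a diffeomorphism with compact support in a circle chart, of the form
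$$
\Id+f\colon(x,p)\longmapsto(x+f(x,p),p),
$$
where $f$ is a real function with compact support and $1+\partial_xf>0$.

\begin{lemma}\label{lem:slides}
The slides generate $\Diff_c(\Sigma)_0$.
\end{lemma}

\begin{proof}
A point of $\Sigma$ has an invariant neighbourhood $S^1\times O$, with $O\subset\RR^d$ open and $d\geqslant2$. Rotations along small circles in $O$ give fields $\xi_1,\ldots,\xi_d$ of period one, which span $\RR^d$ at the given point. Put $\xi_0=\xi_1+\theta$. Each $\xi_l$ is the field $\partial_x$ of a circle chart, where $x$ is the angle of the rotation. These $d+1$ fields form a frame on a small ball around the point.

By fragmentation, it suffices to treat a diffeomorphism $g$ supported in such a ball and $C^1$-close to the identity. The inverse function theorem gives
$$
g(p)=\exp(f_d(p)\xi_d)\cdots\exp(f_0(p)\xi_0)(p),
$$
where the flow times $f_l$ are $C^1$-small functions supported in $\supp g$. Let $g_l(p)$ be the result of applying only the flows of $\xi_0,\ldots,\xi_l$, and put $g_{-1}=\Id$. Each $g_l$ is $C^1$-close to the identity, and so is a diffeomorphism. The maps $g_lg_{l-1}^{-1}$ are slides, and their product is $g$.
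\end{proof}

The next result is the reason why our fields are of class $C^\infty$. It rests on the fact that every Fourier mode on the circle is a combination of fields which are contracted exponentially by a flow.

\begin{proposition}\label{prop:rotate}
Let $g\in\Diff_c(\Sigma)_0$, let $I$ be a compact interval, and let $r\geqslant1$. For all large real $K$ there is a plug $\partial_t+G^K$ on $\Sigma\times I$ with monodromy $g$, such that
$$
K^{-1}\bigl\|(\Theta_{Kt})_*G^K_t\bigr\|_{C^r(\Sigma\times I)}\longrightarrow0\qquad\text{as }K\to\infty.
$$
The fields $G^K_t$ are supported in a compact invariant subset of $\Sigma$ which is independent of $K$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:slides} and concatenation of plugs, we can assume that $g=\Id+f$ is a slide. Choose a compact set $Q_0\subset Q$ with $\supp f\subset S^1\times Q_0$, and a compactly supported invariant function $\chi$ on $Q$ equal to $1$ on $Q_0$. Put
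$$
L=\lceil K^{1/(3r+4)}\rceil,\qquad A=r(3r+4)+2r+2.
$$
In this proof $O_\infty(\delta)$ denotes a function or a field, supported in $S^1\times Q_0$, whose $C^s$-norm is at most $C_s\delta$ for every $s$. The constants $C_s$ do not depend on $L$.

We call a field \emph{elementary} if it has the form
$$
\xi=c(p)\bigl(1-\cos(2\pi kx-\varphi)\bigr)\partial_x,
$$
with $\supp c\subset Q_0$, an integer $1\leqslant k\leqslant L$, and a constant $\varphi$. The field
$$
H=\frac{\chi(p)}{2\pi k}\sin(2\pi kx-\varphi)\,\partial_x
$$
is invariant under $\Theta_s$, and a direct computation gives $[H,\xi]=\xi$. Hence, for all $T$,
\begin{equation}\label{eq:contract}
\exp(\xi)=\exp(-TH)\exp(e^{-T}\xi)\exp(TH).
\end{equation}

\emph{Step 1: approximation of a small slide.} Let $h=\Id+f_1$, with $f_1=O_\infty(\delta)$ and $\delta=L^{-m}$ for a fixed $m\geqslant1$. Expand $f_1$ in a Fourier series in $x$. For all $s$ and $s'$, the coefficients of order $k\geqslant1$ have $C^s$-norm at most $C_{s,s'}\delta k^{-s'}$. Each of $1$, $\cos2\pi kx$ and $\sin2\pi kx$ is half the sum or difference of two functions of the form $1-\cos(2\pi k'x-\varphi)$, with $k'=1$ in the first case and $k'=k$ in the others. Truncating the series at order $L$, we obtain elementary fields $\xi_1,\ldots,\xi_{4L+2}$ with
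$$
f_1\partial_x=\sum_j\xi_j+O_\infty(\delta^2),\qquad\sum_j\|\xi_j\|_{C^s}\leqslant C_s\delta\quad\text{for all }s.
$$
The product $w=\exp(\xi_{4L+2})\cdots\exp(\xi_1)$ is the flow of a time-dependent field, whose $C^s$-norm has time integral at most $C_s\delta$. By Gronwall's inequality this flow is $\Id+O_\infty(\delta)$ at all times. Its integral equation then gives $w=\Id+f_1+O_\infty(\delta^2)$. Therefore
$$
h=wh',\qquad h'=\Id+O_\infty(\delta^2).
$$

\emph{Step 2: factorization of $g$.} Cut the isotopy $\Id+\tau f$, $0\leqslant\tau\leqslant1$, into $L$ equal parts. This writes $g$ as a product of $L$ slides of the form $\Id+O_\infty(L^{-1})$, with uniform constants. Apply Step 1 to each of them, then to the remainder $h'$, and so on, until the remainder is $\Id+O_\infty(L^{-A})$. The number of rounds depends only on $A$. Thus $g$ is exactly a product of $O(L^2)$ factors. Each factor is either such a remainder, or the exponential of an elementary field of size $O_\infty(1)$.

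Rewrite the latter by \eqref{eq:contract}, with $T=A\log L$. We still have $O(L^2)$ factors, and they are now of two kinds. Those of the first kind are generated in unit time by invariant fields $\pm TH$, of $C^r$-norm $O(L^{r+1})$. Those of the second kind have the form $\Id+f_2$ with $f_2=O_\infty(L^{-A})$. They are generated, through the isotopy $\Id+\tau f_2$, by time-dependent fields of $C^r$-norm $O(L^{-A})$.

\emph{Step 3: the plug.} Divide $I$ into equal subintervals, one for each factor. Run the corresponding isotopy in each of them, after a fixed change of parameter which makes it stationary near the ends. This multiplies the $C^r$-norms by $O(L^{2r+2})$. We obtain a plug with monodromy $g$ and $G^K=E+N$, where $E$ is invariant and
$$
\|E\|_{C^r}=O(L^{3r+3}),\qquad\|N\|_{C^r}=O(L^{2r+2-A})=O(K^{-r}).
$$
The rotation $\Theta_{Kt}$ fixes $E$, and it multiplies the $C^r$-norm of $N$ by at most $O(K^r)$. Since $L^{3r+3}/K\to0$, the result follows.
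\end{proof}

\subsection{The Heisenberg core}

Let $\HH=\RR^2\times\RR$ be the Heisenberg group, with product
$$
(\zeta,c)(\zeta',c')=\bigl(\zeta+\zeta',\,c+c'+\det(\zeta,\zeta')\bigr),
$$
and let $\mathrm{Nil}=\HH/(\ZZ^2\times\ZZ)$. This is a closed parallelizable three-manifold with a left action of $\HH$. We denote by $e_1,e_2,\theta$ the generators of the action corresponding to the three coordinates. The central field $\theta$ generates a free circle action.

A map $\gamma=(\zeta,c)\colon R\to\HH$ defines a diffeomorphism $\Phi_\gamma(q,r)=(\gamma(r)q,r)$ of $\mathrm{Nil}\times R$. Computing $(Y\gamma)\gamma^{-1}$, we find
\begin{equation}\label{eq:gauge}
(\Phi_\gamma)_*Y=Y+\sum_{j=1}^2(Y\zeta_j)e_j+\bigl(Yc+\det(\zeta,Y\zeta)\bigr)\theta.
\end{equation}
As in Thurston's example, the coefficient of $\theta$ is quadratic in $\zeta$, while the others are linear.

\begin{proposition}\label{prop:closed}
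Consider a tube in $V$ with $F=\mathrm{Nil}$ and $a=0$. If $V^\circ$ is flexible, then so is $V$.
\end{proposition}

\begin{proof}
As before, let $X$ be a periodic admissible field on $V^\circ$ in normal form, with boxes $P_i$ and time functions $t_i$. Choose smaller boxes $P_i'\subset\Int P_i$, for the same time functions, over whose interiors the plugs are still supported.

Let $c$ be a function on $R$, supported in $\bigcup_i\Int P_i$ and equal to $t_i$ near $P_i'$. Since $Yc=1$ near $P_i'$, there is a function $\mu$, vanishing near every $P_i'$, such that
$$
k=Yc+\mu^2>0\quad\text{on }R.
$$
Put $\zeta=(\mu,\mu z)$, so that $\det(\zeta,Y\zeta)=\mu^2$.

Apply Proposition \ref{prop:rotate}, with $r=i$, to the monodromy of the plug over $P_i'$. We obtain a number $K_i$ and, for each $K\geqslant K_i$, a plug $Y+G^{i,K}$ over $P_i'$ with the same monodromy and
\begin{equation}\label{eq:small}
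K^{-1}\bigl\|(\Theta_{Kt_i})_*G^{i,K}\bigr\|_{C^i(F\times\RR^b)}\leqslant2^{-i}.
\end{equation}
By Lemma \ref{lem:flat}, there is a function $\eps>0$ on $R$, equal to a constant $\eps_i<K_i^{-1/2}$ on each $P_i$, such that the functions
\begin{equation}\label{eq:flat}
\eps,\qquad\frac{\eps}{k},\qquad\frac{\eps\,Y\zeta_j-\zeta_j\,Y\eps}{k}\quad(j=1,2)
\end{equation}
extend smoothly by zero to $\RR^b$. Put $G^i=G^{i,K}$ with $K=\eps_i^{-2}$, and replace the plug over $P_i'$ by $Y+G^i$ for every $i$. The resulting field $X'$ is periodic and admissible.

Let $\kappa$ equal $1$ on $R_2$ and be supported in $R_3$. Set $\Phi=\Phi_\gamma$, where
$$
\gamma=(\kappa\zeta/\eps,\ \kappa c/\eps^2).
$$
As $\eps$ is locally constant near $\supp c$, the coefficient of $\theta$ in \eqref{eq:gauge} is $k/\eps^2$ over $R_2$. Over $P_i'$ we have $k=1$, and $\Phi$ is the rotation $\Theta_{t_i/\eps_i^2}$. Therefore, over $R_1$,
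\begin{align*}
\frac{\eps^2}{k}\,\Phi_*X'={}&\theta+\frac{\eps^2}{k}\,Y+\sum_{j=1}^2\frac{\eps\,Y\zeta_j-\zeta_j\,Y\eps}{k}\,e_j\\
&+\sum_i\eps_i^2\,(\Theta_{t_i/\eps_i^2})_*G^i.
\end{align*}
The terms of the last sum have compact support in $F\times R$, and by \eqref{eq:small} the sum converges in $C^\infty(F\times\RR^b)$. Together with \eqref{eq:flat}, this shows that the right-hand side extends smoothly across $B$, with value $\theta$.

Thus a positive multiple of $\Phi_*X'$ extends to a periodic field on $V$. Replacing $\kappa$ by $\lambda\kappa$ gives a fibrewise isotopy from the identity to $\Phi$, so $\Phi_*X'$ is admissible. By Lemma \ref{lem:homotopy}, the extension is homotopic to $Z$.
\end{proof}

\section{Existence and characteristic classes}\label{sec:existence}

We now combine the two extension results, and draw some topological consequences.

\subsection{The existence theorem}

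\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension $n\geqslant8$. Every nowhere vanishing vector field on $M$ is homotopic, through nowhere vanishing fields, to a $C^\infty$ vector field all of whose orbits are closed.
\end{theorem}

\begin{proof}
We can assume that $M$ is connected and that $\chi(M)=0$, since otherwise there is no such field. Embed $\mathrm{Nil}$ in a coordinate ball of $M$. Its normal bundle is stably trivial of rank $n-3>3$, and hence trivial. This gives a tube $\mathrm{Nil}\times\RR^{n-3}\subset M$, because $n-3\geqslant5$. By Proposition \ref{prop:closed}, it suffices to show that $M\setminus\mathrm{Nil}$ is flexible.

This manifold is diffeomorphic to the interior of a compact connected manifold $W$, with connected boundary $\mathrm{Nil}\times S^{n-4}$ and with $\chi(W)=0$. By Proposition \ref{prop:round}, there is a sequence
$$
S^1\times D^{n-1}=W_0\subset W_1\subset\cdots\subset W_m\cong W,
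$$
in which $W_l$ is obtained from $W_{l-1}$ by attaching a round handle $S^1\times D^b\times D^a$ along $S^1\times\partial D^b\times D^a$. Here $a,b\geqslant1$ and $a+b=n-1$.

The interior of $W_0$ is flexible, because every nowhere vanishing field on it is homotopic to the generator of the $S^1$ factor. The interior of the $l$-th handle is a tube in $\Int W_l$, with core $S^1\times\{0\}\times\Int D^a$. The complement of this core is diffeomorphic to $\Int W_{l-1}$. By Proposition \ref{prop:open} and induction, $\Int W_m$ is flexible.
\end{proof}

A closed manifold with a line field has Euler characteristic zero. Theorem \ref{thm:main} and Hopf's theorem therefore give the following.

\begin{corollary}\label{cor:euler}
A closed connected manifold of dimension at least eight has a smooth foliation by circles if and only if its Euler characteristic is zero.
\end{corollary}

This applies to every closed manifold of odd dimension at least nine, and in particular to the hyperbolic ones, whose simplicial volume is positive.

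\begin{remark}
The bound $n\geqslant8$ is the sum of the dimension of $\mathrm{Nil}$ and the five dimensions needed for the form $\alpha$ in \eqref{eq:alpha}. The statement is false for $n=3$ by \cite{Ep}. We do not know what happens for $4\leqslant n\leqslant7$.
\end{remark}

\subsection{Characteristic classes}

In even dimension $n\geqslant8$, connected sum with $S^2\times S^{n-2}$ or $S^3\times S^{n-3}$ changes the Euler characteristic by $2$ or $-2$, and preserves the bordism class. Hence Corollary \ref{cor:euler} has the following consequence.

\begin{corollary}\label{cor:bordism}
An oriented bordism class of dimension $n\geqslant8$ contains a manifold smoothly foliated by circles if and only if its representatives have even Euler characteristic. In particular, in these dimensions no non-zero rational linear combination of Pontryagin numbers vanishes on all such manifolds.
\end{corollary}

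To finish, consider a foliation of codimension $q$ with framed normal bundle. Let $c_i$ be the $i$-th Chern--Weil form of a Bott connection, and let $h_i$ be its Chern--Simons form relative to the framing, so that $dh_i=c_i$. By Bott's vanishing theorem, $h_i\wedge c_j$ is closed when $i+j>q$. Its cohomology class is one of the secondary classes of the foliation (see \cite{Hu}).

\begin{corollary}\label{cor:secondary}
There is a smooth foliation of codimension seven on a closed manifold, with framed normal bundle and all leaves compact, for which $[h_4\wedge c_4]\neq0$.
\end{corollary}

\begin{proof}
There is a closed almost parallelizable eight-manifold of non-zero signature \cite{MK}. Taking connected sums with itself and with products of spheres, we obtain a closed connected oriented $M^8$ with $\chi(M)=0$, $p_1(M)=0$ and $p_2(M)\neq0$ in real cohomology. Choose a periodic field on $M$, and let $\pi\colon P\to M$ be the $SO(7)$-bundle of oriented orthonormal frames normal to it. The preimages of the orbits form a foliation of $P$ of codimension seven, with compact leaves and a tautological normal framing.

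We use a Bott connection pulled back from $M$. Then $c_4$ is the pull-back of an eight-form which represents a non-zero multiple of $p_2(M)$. The real cohomology of $SO(7)$ is an exterior algebra on classes $x_3,x_7,x_{11}$, which transgress to $p_1,p_2,p_3$. The restriction of $h_4$ to a fibre represents a non-zero multiple of $x_7$ \cite{CS}. Thus $[h_4\wedge c_4]$ is represented, in the spectral sequence of $\pi$, by a non-zero multiple of $p_2\otimes x_7\in E_2^{8,7}$.

As $p_1$ and $p_3$ vanish, the only non-zero differential is $d_8$. The group $E_8^{0,14}$ is spanned by $x_3x_{11}$, on which $d_8$ is zero. Hence $p_2\otimes x_7$ survives, and the class is non-zero.
\end{proof}

\appendix

\section{Round handle decompositions}\label{sec:round}

Theorem \ref{thm:main} uses a round handle decomposition with no round handles of top index. We derive it here by Asimov's method \cite{As1}. A round $j$-handle in dimension $n$ is a copy of $S^1\times D^j\times D^{n-1-j}$, attached along $S^1\times\partial D^j\times D^{n-1-j}$. We rely on the following case of Asimov's fundamental lemma of round handles.

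\begin{lemma}[\cite{As1}]\label{lem:asimov}
Let $n\geqslant4$ and $1\leqslant j\leqslant n-2$. Let $W'$ be obtained from a compact $n$-manifold $W$ by attaching a $j$-handle and a $(j+1)$-handle along disjoint subsets of $\partial W$. Assume that $\partial W$ and $\partial W'$ are connected. Then $W'$ is diffeomorphic to $W$ with one round $j$-handle attached.
\end{lemma}

\begin{proposition}\label{prop:round}
Let $W$ be a compact connected manifold of dimension $n\geqslant8$, with non-empty connected boundary and $\chi(W)=0$. Then $W$ is diffeomorphic to a manifold obtained from $S^1\times D^{n-1}$ by successively attaching round handles of indices between $1$ and $n-2$.
\end{proposition}

\begin{proof}
Take a handle decomposition of $W$, ordered by index, with one $0$-handle and no $n$-handles. After inserting a cancelling pair, we can assume that the first two handles form $S^1\times D^{n-1}$. All the intermediate boundaries are connected. Indeed, handles of index at most $n-2$ do not disconnect the boundary, handles of index $n-1$ never decrease its number of components, and $\partial W$ is connected.

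Put $E_i=S^i\times D^{n-i}$ for $1\leqslant i\leqslant n-2$. Attaching a trivial $i$-handle amounts to taking the boundary sum with $E_i$. Attach the remaining handles of $W$ one at a time. Together with a handle of index $j$, attach a disjoint trivial handle, of index $j+1$ if $j\leqslant n-3$ and of index $j-1$ otherwise. By Lemma \ref{lem:asimov}, each step is the attachment of one round handle. We arrive at a boundary sum
$$
W\natural E_{i_1}\natural\cdots\natural E_{i_s}.
$$
Round handles do not change the Euler characteristic, so $\sum_l(-1)^{i_l}=0$.

If a summand $E_i$ has $i\leqslant n-4$, cancel it by an $(i+1)$-handle and attach a disjoint trivial $(i+2)$-handle. This is again one round handle, and it replaces $E_i$ by $E_{i+2}$. After finitely many steps, all the summands are $E_{n-3}$ or $E_{n-2}$, and there are equally many of each. We remove them in pairs, by disjoint cancelling handles of indices $n-2$ and $n-1$. Each such pair is a round $(n-2)$-handle, and the final result is $W$.
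\end{proof}

\end{document}
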